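# Hénon maps with Julia sets of positive volume, for every dissipative Jacobian

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ and every $b$ with $0<|b|<1$, we construct a complex Hénon map of degree $d$ and Jacobian $b$ whose Julia set $J^+$ has positive volume near each of its points. The volume comes from the basin of a wild Cantor attractor. Such maps accumulate on every non-persistent homoclinic tangency of a dissipative family, and on the whole bifurcation locus of a moderately dissipative family. The proof extends the crossed-mapping method of Hubbard and Oberste-Vorth to Lebesgue-typical orbits of a non-hyperbolic map.

## 1. Introduction

A *Hénon map* $H$ is a finite composition of automorphisms $(x,y)\mapsto(P(x)-by,x)$ of $\mathbb C^2$, with $\deg P\ge2$ and $b\neq0$. It is *dissipative* if its constant Jacobian has modulus less than 1. Let $K^+$ be the set of points with bounded forward orbit, let $J^+=\partial K^+$, and let $J^*$ be the closure of the saddle periodic points. Volume means Lebesgue measure on $\mathbb C^2$. We ask when $J^+$ can have positive volume.

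### Previous results

In one variable, Buff and Chéritat [BC] constructed Julia sets of positive area. Avila and Lyubich [AL] constructed such sets for Feigenbaum polynomials.

In two variables, $K^+$ has zero volume when $|\operatorname{Jac}H|>1$ [FM]. Wolf [W] obtained attracting basins of Hénon maps whose boundaries have dimension arbitrarily close to 4. Peters and Wold [PW] obtained Fatou–Bieberbach domains whose boundaries have positive volume, using sequences of automorphisms instead of a single map.

The closest result is an announcement. Lyubich states in the lecture abstract [L2] that the examples of [AL] "admit a perturbation to polynomial automorphisms of $\mathbb C^2$". Credit for the existence of perturbative examples belongs there. I know of no written proof, and the announcement is not used below.

### New results

Call $H$ **wild** if there is an invariant Cantor set $\mathcal A\subsetneq J^*$, on which $H$ is minimal and uniquely ergodic, such that
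$$\mathcal B=\{Z\in J^+:\operatorname{dist}(H^nZ,\mathcal A)\to0\}$$
has positive volume in every open set that meets $J^+$.

**Theorem A.**

1. For every $d\ge3$ and every $b\in\mathbb C$ with $0<|b|<1$, there are $M,s\in\mathbb C$, $M\ne0$, such that $(x,y)\mapsto(M(x^d-x^2)+s-by,\,x)$ is wild.
2. For every $b$ with $0<|b|<1/4$, there is $c$ such that $(x,y)\mapsto(x^2+c-by,\,x)$ is wild.

**Theorem B.** In a holomorphic family of dissipative Hénon maps of degree $d$, every parameter with a non-persistent homoclinic tangency is a limit of wild parameters. If $|\operatorname{Jac}|<d^{-2}$ throughout the family, then every point of the bifurcation locus is a limit of wild parameters.

Here the bifurcation locus is that of [DL]: the set of parameters near which some periodic point changes type.

**Corollary C.** There is a cubic Hénon map with an attracting fixed point whose basin, a Fatou–Bieberbach domain, has a boundary of positive volume near each of its points.

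These results are not restricted to perturbations of one-dimensional maps. By [FM], Theorem A decides for each $d\ge3$ and each Jacobian off the unit circle whether positive volume occurs. The case $|b|=1$ is not settled here, nor is the full range $1/4\le|b|<1$ for $d=2$.

Since $J^*$ is transitive, $\mathcal A$ is a Cantor set that attracts positive volume and lies strictly inside a transitive set. This is the complex form of the wild attractor asked for by van Strien and Berger [X, Question 1]. We make no claim about the real form of their question.

### Method

Hubbard and Oberste-Vorth [HO] surround an orbit of a hyperbolic polynomial by a telescope of discs. They thicken it to a sequence of crossed mappings of bidiscs, which determines a stable disc of the Hénon map.

We apply this idea to an induced map that moves between renormalization levels. Along a typical orbit, the two-dimensional error decays faster than the orbit approaches the singularities of the induced map. The resulting stable discs are disjoint and move holomorphically, so quasiconformality preserves positive area.

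We also use the Hénon renormalization of [CLM] and [Ha], McMullen's expansion argument [M1], Poincaré series in the spirit of [AL], and the rescaling near a tangency of [PT].

## 2. Quoted results

Write $P_c(z)=z^2+c$, and write $|B|$ for the area of $B\subset\mathbb C$.

**(Q1)** There is $c_*$ such that $P_{c_*}$ is infinitely renormalizable with stationary primitive combinatorics, of period $p$ say, has a priori bounds, and has a Julia set of positive area [AL, Theorem 1.1]. This Julia set carries no invariant line field, so $c_*$ lies on the boundary of the Mandelbrot set [M1].

**(Q2)** Normalize quadratic-like germs by $h'(0)=0$ and $h''(0)=2$. Let $Rh$ be the normalized linear rescaling of $h^p$. Then $R^nP_{c_*}$ converges to a quadratic-like fixed point $f$ of $R$, uniformly near the filled Julia set $K$ of $f$. Moreover $f$ is hybrid equivalent to $P_{c_*}$ [M2], [L1, §6].

Thus $K$ is connected, has empty interior, and satisfies $|K|>0$. For some $0<|\lambda|<1$ we have $f^p(\lambda z)=\lambda f(z)$ near $K$. The sets $f^j(\lambda K)$, $0\le j<p$, are disjoint subsets of $K$.

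**(Q3)** The space of germs $v$ holomorphic near $K$ with $v'(0)=v''(0)=0$ has a $DR(f)$-invariant splitting $E^s\oplus E^u$. The iterates of each vector of $E^s$ tend to zero. The space $E^u$ is a line, with eigenvalue of modulus greater than 1. See [L1, §6], which applies to complex combinatorics with a priori bounds [L1, §1.5].

**(Q4)** For a Hénon map, the stable manifold of any saddle is a dense subset of $J^+$. The boundary of any attracting basin is $J^+$. The set $J^*$ is the support of a mixing invariant measure [BS], [BLS].

**(Q5)** In a dissipative family of constant degree, a parameter with a non-persistent homoclinic tangency is a limit of parameters with a *generic tangency*. This means a quadratic homoclinic tangency that unfolds with nonzero speed in a one-parameter subfamily. If $|\operatorname{Jac}|<d^{-2}$, generic tangencies accumulate on every point of the bifurcation locus. See [DL] together with [D, Corollary A.2 and the discussion following it].

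**(Q6)** Each map of a holomorphic motion of a subset of $\mathbb C$ over a disc extends to a quasiconformal homeomorphism [S]. In particular, it preserves positivity of area.

## 3. An induced map in one variable

### 3.1. Self-similarity

Represent $f$ as a quadratic-like map $\Omega_1\to\Omega_0$ between analytic Jordan domains. Put $\Omega_k=f^{-k}(\Omega_0)$, so that $\Omega_{k+1}\Subset\Omega_k$ and $\bigcap\Omega_k=K$.

The critical values of $f^{p-1}$ avoid $\lambda K$. So on some $\Omega_N$ there is a univalent branch $g_0(z)=f^{-(p-1)}(\lambda z)$ fixing $f(0)$. Put $g_j=f^jg_0$ for $0\le j<p$. The fixed point equation gives
$$fg_j=g_{j+1}\quad(j<p-1),\qquad g_{p-1}(z)=\lambda z,\qquad f(\lambda z)=g_0(f(z)).\tag{1}$$

The sets $g_j(K)=f^{j+1}(\lambda K)$ are disjoint. Also $f^pg_j=g_jf$, so for large $N$ we have $g_j(\Omega_{N+k})\subset\Omega_{pk}$ for all $k$. After renaming a sufficiently deep $\Omega_k$ as $\Omega_0$, we may therefore assume:

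- the $g_j$ are univalent near $\overline{\Omega}_0$;
- the sets $g_j(\overline\Omega_0)$ are disjoint subsets of $\Omega_{10}$;
- $f$ is quadratic-like on $\Omega_0$, and the convergence in (Q2) holds near $\overline\Omega_0$.

For a word $w=j_1\dots j_n$, possibly empty, put $|w|=n$ and $g_w=g_{j_1}\circ\dots\circ g_{j_n}$. The diameters of $g_w(\Omega_0)$ decay exponentially in $|w|$. Let $\Lambda\subset K$ be the limit Cantor set of this system. Then $0\in\Lambda$ and $f(\Lambda)\subset\Lambda$, so $\Lambda$ contains all critical values of all iterates of $f$.

Read a word of length $n$ as the integer $w=\sum j_ip^{i-1}$. By (1), $fg_w=g_{w+1}$ unless $w=p^n-1$, and $f(\lambda^nz)=g_0^nf(z)$. Hence, for $z\in\Omega_1$,
$$f^{w+1}(\lambda^nz)=g_w(f(z)),\qquad f^{p^n-1-w}(g_w(z))=\lambda^nz.\tag{2}$$
In particular $f^{p^n}(\lambda^nz)=\lambda^nf(z)$.

### 3.2. Tiles and itineraries

Put
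$$V=\Omega_6,\qquad U=\Omega_7,\qquad Q=U\setminus\bigcup_jg_j(U).$$
The set $\overline Q$ is compact in the connected open set $V\setminus\Lambda$. Since $\Lambda\cap\lambda^nV=\lambda^n\Lambda$, we have
$$\lambda^n(V\setminus\Lambda)\subset V\setminus\Lambda.\tag{3}$$

Define *tiles* $Q_w=g_w(Q)$. Introduce one extra symbol $*$, with
$$Q_*=V\setminus U,\qquad g_*(z)=z/\lambda,\qquad |*|=-1.$$
The tiles partition $V\setminus\Lambda$, and $g_w^{-1}(Q_w)\subset Q$ in all cases. For $X\in Q_w$ put $\delta(X)=\operatorname{dist}(X,\mathbb C\setminus Q_w)$.

**Lemma 1.** We have $|\Lambda|=0$, and $\int_V\delta^{-\alpha}<\infty$ for some $\alpha>0$.

*Proof.* By Koebe distortion, $|g_w(Q)|\ge c|g_w(U)|$ for all words $w$, with a fixed $c>0$. Hence $\sum_{|w|=k}|g_w(U)|\le(1-c)^k|U|$, and $|\Lambda|=0$.

The tiles with $|w|<k$ are bounded by $O(p^k)$ curves of bounded length. Therefore
$$|\{\delta<r\}|\le C(1-c)^k+Cp^kr\qquad(0<r<1).$$
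Taking $p^k$ comparable to $r^{-1/2}$ bounds this by a constant times a positive power of $r$. ∎

Starting from $X_0=z$ and $m_0=0$, define the *itinerary* of $z$ by
$$X_t\in Q_{w_t},\qquad Y_t=g_{w_t}^{-1}(X_t),\qquad X_{t+1}=f(Y_t),\qquad m_{t+1}=m_t+|w_t|.$$
We call $m_t$ the *level*. Note that $m_{t+1}\ge m_t-1$.

As long as the levels are nonnegative, (2) shows that
$$\lambda^{m_0}X_0,\quad\lambda^{m_1}Y_0,\quad\lambda^{m_1}X_1,\quad\lambda^{m_2}Y_1,\ \dots\tag{4}$$
occur in this order on the $f$-orbit of $z$. The passage from $\lambda^{m_{t+1}}Y_t$ to the next point takes $p^{m_{t+1}}\ge1$ iterates. The other passages may take none.

Suppose $z\in K$. Whenever $m_t=0$ we have $X_t\in K\subset U$, so $w_t\neq*$. Thus the levels never become negative. The itinerary is therefore infinite for every $z$ in the full-measure subset
$$K_0=K\setminus\bigcup_{s\ge0}f^{-s}(\Lambda).$$
Conversely, a point with an infinite itinerary and nonnegative levels never escapes. Hence, for $z\in K_0$,
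$$X_T\in K\quad\text{whenever } m_t\ge m_T\text{ for all }t\ge T.\tag{5}$$

### 3.3. Typical itineraries

The set $f^{-1}(\lambda K)$ consists of two disjoint conformal copies of $K$. One is $g_{p-2}(K)$; call the other $K'$. By (1), $K'$ is disjoint from the forward invariant set $\bigcup g_j(K)$, and $f$ maps $K'$ into that set. Thus $K'$ is a compact subset of $V\setminus\Lambda$ of positive area.

**Lemma 2.** There is $C$ such that, for all $n\ge0$ and all Borel sets $B\subset Q$,
$$\sum_{t\ge0}|\{z\in K_0:m_{t+1}=n,\ Y_t\in B\}|\le C|B|.$$

*Proof.* Regard $f$ as a map $U\to V$. For $Y\in V\setminus\Lambda$ put
$$\Xi_n(Y)=|\lambda|^{2n}\sum_{s\ge0}\ \sum_{f^s(z)=\lambda^nY}|(f^s)'(z)|^{-2}.$$
Then $\int_B\Xi_n=\sum_s|f^{-s}(\lambda^nB)|$. By (4), this bounds the sum in the statement.

If $D\subset V\setminus\Lambda$ is a disc, then by (3) all inverse branches of all iterates are univalent on $\lambda^nD$. Koebe distortion along finitely many overlapping discs gives
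$$\sup_{\overline Q}\Xi_n\le C\inf_{K'}\Xi_n,$$
with $C$ independent of $n$.

By (2), an orbit starting in $\lambda^nK'$ returns to $\lambda^nK$ only at multiples of $p^n$. At those times it lies in $\lambda^n\bigcup g_j(K)$. So it never returns to $\lambda^nK'$, and the sets $f^{-s}(\lambda^nK')$ are disjoint. Hence $\int_{K'}\Xi_n\le|V|$, and $\sup_{\overline Q}\Xi_n\le C|V|/|K'|$. ∎

**Lemma 3.** Fix $\eta>0$. For almost every $z\in K_0$, we have $m_t\to\infty$, and there is $c(z)>0$ with
$$\delta(X_t)\ge c(z)e^{-\eta m_t}\qquad(t\ge0).$$

*Proof.* Since $f'\ne0$ on $\overline Q$, Lemma 1 gives $\int_Q(\delta\circ f)^{-\alpha}<\infty$. By Lemma 2,
$$\int_{K_0}\sum_{t\ge1}e^{-\alpha\eta m_t}\delta(X_t)^{-\alpha}\le C\sum_{n\ge0}e^{-\alpha\eta n}\int_Q(\delta\circ f)^{-\alpha}<\infty.$$
So the terms of the series tend to zero almost everywhere. Both claims follow, because $\delta$ is bounded and $\delta(X_0)>0$ almost everywhere. ∎

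**Lemma 4.** There are $C,\mu>1$ such that each itinerary with $z\in K_0$ has weights $\sigma_t\in[C^{-1},C]$ satisfying
$$\sigma_{t+1}\,\big|(g_{w_{t+1}}^{-1}\circ f)'(Y_t)\big|\ge\mu\,\sigma_t.$$

*Proof.* Let $\sigma$ be the hyperbolic density of $V\setminus\Lambda$. With $n=m_{t+1}$, put $\sigma_t=|\lambda|^n\sigma(\lambda^nY_t)$. By (3), $\sigma_t\le\sigma(Y_t)$. Since $0$ and $\lambda^nf(0)$ lie in $\Lambda$, $\sigma_t$ is at least the hyperbolic density of $\mathbb C\setminus\{0,f(0)\}$ at $Y_t$. Compactness of $\overline Q$ gives the bounds on $\sigma_t$.

The map $f:U\setminus f^{-1}\Lambda\to V\setminus\Lambda$ is a covering whose domain lies in its range. So its derivative has norm at least 1 for $\sigma$. That norm is the ratio of the hyperbolic densities of the two domains.

Let $a\in K'$ satisfy $f(a)=0$. By (2) and (3), $\lambda^na\in f^{-1}\Lambda\setminus\Lambda$. By (3) and the Schwarz lemma, its $\sigma$-distance from $\lambda^nY_t$ is uniformly bounded.

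Take a universal covering $\mathbb D\to V\setminus\Lambda$ sending $0$ to $\lambda^na$. The ratio of densities at $\lambda^nY_t$ is at least the ratio of the densities of $\mathbb D\setminus\{0\}$ and $\mathbb D$, at a point a bounded distance from $0$. So it is at least some fixed $\mu>1$.

Finally, by (2), the germ $\lambda^{m_{t+1}}u\mapsto\lambda^{m_{t+2}}g_{w_{t+1}}^{-1}f(u)$ is a positive iterate of $f$. It therefore expands $\sigma$ by at least $\mu$. ∎

## 4. Renormalization in two variables

For a function $\phi(x,y)$ write $F_\phi(x,y)=(\phi(x,y),x)$. Functions of one variable are regarded as independent of $y$. For a plane domain $D$, write $D^2=D\times D$.

Let $\mathcal X$ be the affine Banach space of $\phi\in H^\infty(\Omega_2^2)$ with $\partial_x\phi(0,0)=0$ and $\partial_x^2\phi(0,0)=2$.

**Lemma 5.** Let $h\in H^\infty(D)$, $q\ge2$ and $\ell\ne0$. Let $g$ be univalent near $\overline\Omega_0$. Let $k$ be holomorphic near $\overline\Omega_2$ and normalized, with $k(\overline\Omega_2)\subset\Omega_0$ and $k(\overline\Omega_3)\subset\Omega_1$. Assume
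$$h^jg(\overline\Omega_0)\subset D\quad(0\le j<q),\qquad h^{q-1}g(z)=\ell z,\qquad h(\ell z)=g(k(z)).$$
Then for $\phi$ near $h$ in $H^\infty(D^2)$ there are $\mathcal R\phi\in\mathcal X$ and injective holomorphic maps $G_\phi$ on $\Omega_1^2$ and $E_\phi$ on $g(\Omega_0)\times\ell\Omega_0$. They depend holomorphically on $\phi$ in the supremum norm and satisfy
$$\mathcal Rh=k,\qquad G_h(x,y)=(g(x),\ell y),\qquad E_h(x,y)=(g^{-1}(x),y/\ell),$$
$$G_\phi E_\phi=\mathrm{id}\ \text{ on }g(\Omega_2)\times\ell\Omega_2,\qquad F_\phi^qG_\phi=G_\phi F_{\mathcal R\phi}\ \text{ on }\Omega_3^2.\tag{6}$$
The derivative of $\mathcal R$ is compact.

*Proof.* Let $\pi_1,\pi_2$ be the coordinate projections, and put $\mathcal E(x,y)=(\pi_1F_\phi^{q-1}(x,y),y)$. Near the closure of $g(\Omega_0)\times\ell\Omega_0$, this map is close to the injective map $(\ell g^{-1}(x),y)$. So it is injective there. Its inverse is defined on any prescribed compact subset of $(\ell\Omega_0)^2$ when $\phi$ is close enough to $h$.

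Since $\pi_2F_\phi^q=\pi_1F_\phi^{q-1}$, we have $\mathcal EF_\phi^q\mathcal E^{-1}=F_{\tilde\phi}$ on a fixed neighbourhood of $(\ell\overline\Omega_2)^2$. For $\phi=h$ we get $\tilde\phi=\ell k(x/\ell)$.

By the implicit function theorem there is a unique small $a$ with $\partial_x\tilde\phi(a,a)=0$. Put $L(x)=a+2x/\partial_x^2\tilde\phi(a,a)$, which is close to $\ell x$. Define
$$\mathcal R\phi=L^{-1}\circ\tilde\phi\circ(L\times L),\qquad G_\phi=\mathcal E^{-1}\circ(L\times L),\qquad E_\phi=(L\times L)^{-1}\circ\mathcal E.$$
The identities follow. All compositions and inversions take place with compact inclusions, so they depend holomorphically on $\phi$. Finally, $\mathcal R\phi$ is bounded on a fixed neighbourhood of $\overline\Omega_2^{\,2}$, so Montel's theorem gives compactness. ∎

From now on $\mathcal R$ is the operator obtained from $D=\Omega_2$, $h=k=f$, $q=p$, $g=g_0$ and $\ell=\lambda$. It fixes $f\in\mathcal X$ and agrees with $R$ on functions of $x$ alone.

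**Lemma 6.** The fixed point $f$ of $\mathcal R$ is hyperbolic, with at most one unstable direction.

*Proof.* The Jacobian of $F_\phi$ is $-\partial_y\phi$. Taking Jacobians in (6) gives $\partial_y\mathcal R\phi=O(\|\phi-f\|^p)$ on $\Omega_3^2$. So the range of $D\mathcal R(f)$ consists of functions of $x$ alone.

By compactness, the spectral subspace $N$ for eigenvalues of modulus at least 1 is finite dimensional. It lies in that range, hence in the space of (Q3). It meets $E^s$ trivially, so it embeds equivariantly in the quotient by $E^s$. That quotient is a line on which the eigenvalue has modulus greater than 1. ∎

By the stable manifold theorem, the $\phi$ whose orbits stay in a suitable small neighbourhood of $f$ form a complex submanifold $\mathcal W=\{\chi=0\}$, where $\chi$ is one holomorphic function. There is $\theta<1$ with $\|\mathcal R^n\phi-f\|\le C\theta^n$ on $\mathcal W$.

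Say that a Hénon map $H$ is **of type $f$** if there are $N\ge1$, $\phi\in\mathcal W$ and an injective holomorphic map $\Psi:\Omega_1^2\to\mathbb C^2$ with
$$H^N\Psi=\Psi F_\phi\quad\text{on }\Omega_3^2.$$

**Lemma 7.** Let $\phi_{n,c}(x,y)$ be holomorphic in $(x,y,c)$ on domains exhausting $\mathbb C^3$, and converge locally uniformly to $x^2+c$. Suppose that, on any given compact set of $(x,y,c)$ and for large $n$, the map $F_{\phi_{n,c}}$ represents an iterate of a Hénon map $H_{n,c}$ in an injective holomorphic chart. Then for large $n$ there are $c_n\to c_*$ such that $H_{n,c_n}$ is of type $f$.

*Proof.* Take $j$ so large that $k=R^jP_{c_*}$ is close to $f$ near $\overline\Omega_0$ and lies in $\mathcal W$. Write $k(z)=\ell^{-1}P_{c_*}^q(\ell z)$, with $q=p^j$.

Let $\Omega^+$ be a Jordan domain slightly larger than $\Omega_0$. The component $D^+$ of $k^{-1}(\Omega^+)$ containing $0$ maps onto $\Omega^+$ with degree two. It is symmetric because $k$ is even. Hence $\ell^{-1}P_{c_*}^{q-1}$ maps $P_{c_*}(\ell D^+)$ conformally onto $\Omega^+$. Let $g$ be its inverse.

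Lemma 5 now applies to $h=P_{c_*}$ on a large disc $D$. Call the resulting operator $\mathcal R_0$. The function $c\mapsto\chi(\mathcal R_0P_c)$ vanishes at $c_*$. At each of its zeros, the points $P_c^{qp^i}(0)$ tend to $0$, so $c$ is in the Mandelbrot set. By (Q1), the function is not identically zero.

Hurwitz's theorem gives $c_n\to c_*$ with $\chi(\mathcal R_0\phi_{n,c_n})=0$. Composing the given chart with the map $G$ of Lemma 5 proves the claim. ∎

## 5. Crossed mappings along typical itineraries

**Theorem 8.** Every Hénon map of type $f$ is wild.

*Proof.* Let $F_n,G_n,E_n$ be the maps associated with $\mathcal R^n\phi$. Their limits are
$$F_\infty(x,y)=(f(x),x),\qquad G_\infty(x,y)=(g_0(x),\lambda y),\qquad E_\infty(x,y)=(g_0^{-1}(x),y/\lambda).$$
By (6), we may replace $\phi$ by a deep renormalization, changing $N$ and $\Psi$ accordingly. So we may assume that each of $F_n,G_n,E_n$ is within $\varepsilon\theta^n$ of its limit, with $\varepsilon$ as small as we wish. The finitely many smallness conditions imposed below depend only on $\theta$ and on data attached to $f$.

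We identify $\Omega_1^2$ with its image under $\Psi$, so that $F_0=H^N$ on $\Omega_3^2$. Put $\iota(u)=(f(u),u)$.

### Step 1. Saddles and the attractor

Let $\zeta$ be a repelling periodic point of $f$. Then $\iota(\zeta)$ is a hyperbolic periodic point of $F_\infty$, with a vertical local stable manifold. The map $F_\infty$ sends $\{\zeta\}\times\Omega_2$ to this point, and $f'(\zeta)\ne0$. Persistence of local stable manifolds and the implicit function theorem give:

**(S)** For large $n$, the stable manifold of a saddle of $F_n$ contains a graph $x=\psi_n(y)$, $y\in V$, where $\psi_n\to\zeta$ uniformly.

For $0\le j<p$, the maps $\Theta_{n,j}=F_n^jG_n$ send $\Omega_1^2$ into $\Omega_{10}^2$, and their images have disjoint closures. They are injective, because $F_n$ is conjugate to a restriction of an iterate of $H$. They contract the Kobayashi metric of $\Omega_1^2$ uniformly.

For $w=j_1\dots j_n$, put $\Theta_w=\Theta_{0,j_1}\circ\dots\circ\Theta_{n-1,j_n}$, and call its image a *piece of level $n$*. The pieces shrink to a Cantor set $\mathcal A_0$.

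By (6), $F_0\Theta_w=\Theta_{w+1}$ unless $w=p^n-1$. With $\Phi_n=G_0\circ\dots\circ G_{n-1}$, we obtain
$$F_0^w\Phi_n=\Theta_w\quad(0\le w<p^n),\qquad F_0^{p^n}\Phi_n=\Phi_nF_n\ \text{ on }\Omega_3^2.\tag{7}$$
Thus $F_0|_{\mathcal A_0}$ is the base-$p$ adding machine.

The sets $H^i(\mathcal A_0)$ are minimal for $H^N$, so any two are equal or disjoint. Their union $\mathcal A$ is therefore a Cantor set on which $H$ is minimal and uniquely ergodic. By (S) and (7), every deep piece contains a saddle of $H$. Hence $\mathcal A\subset J^*$. The inclusion is strict, since $\mathcal A$ contains no periodic point.

### Step 2. Lifting the induced map

Let a point $Z$ "at level $n$" represent $\Phi_n(Z)$. We use three moves:

- $F_n$ keeps the level and advances the represented point by $p^n$ iterates of $F_0$;
- $E_n$ raises the level by one and leaves the represented point unchanged;
- $G_{n-1}$ lowers the level by one and leaves the represented point unchanged.

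For $w=j_1\dots j_k$ define
$$T_{m,w}=\big(E_{m+k-1}F_{m+k-1}^{\,p-1-j_k}\big)\circ\dots\circ\big(E_mF_m^{\,p-1-j_1}\big)\circ F_m.$$
For $m\ge1$ put $T_{m,*}=G_{m-1}F_m$. In both cases the level changes from $m$ to $m+|w|$.

For $|\tau|<2$, define $T^\tau_{m,w}$ by replacing each $F_n$ with $F_\infty+\tau(F_n-F_\infty)$, and likewise each $E_n$ and $G_n$. The interpolated maps need not satisfy (6). We use (6) only at $\tau=1$.

By (1),
$$F_\infty(x,y)=\iota(x),\qquad E_\infty\iota(\lambda u)=\iota(u),\qquad G_\infty\iota(u)=\iota(\lambda u).$$
Consequently $T^0_{m,w}(g_w(u),y)=\iota(u)$.

Fix $r>0$ so small that, for each $Y\in\overline Q$:

- $D(Y,2r)\subset V$, and $f$ is univalent on $D(Y,r)$;
- $\lambda^{-1}D(Y,r)\subset\Omega_5$ if $Y\in\lambda\overline V$.

Let $Y\in g_w^{-1}(Q_w)$, $u\in D(Y,r)$ and $y\in V$. In computing $T^0_{m,w}(g_w(u),y)$, the moves $F_\infty$ and $G_\infty$ are applied in $\Omega_4^2$. The move $E_\infty$ is applied in $g_0(\Omega_5)\times\lambda V$. These sets are compactly contained in the domains in (6), and the limit maps are Lipschitz on fixed neighbourhoods of them.

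There are at most $p(|w|+2)$ moves, and all their indices are at least $m-1$. Induction on the moves gives a constant $C_0$ such that
$$T^\tau_{m,w}(g_w(u),y)=(f(u)+e,\ u+e'),\qquad|e|+|e'|\le C_0^{|w|+2}\varepsilon\theta^m.\tag{8}$$
This holds whenever the bound on the right is below a fixed positive constant. In that case all moves are applied within the domains in (6), and $e,e'$ are holomorphic in $(u,y,\tau)$.

### Step 3. Stable discs

For an itinerary with $z\in K_0$, let $f_t^{-1}$ be the inverse of $f|_{D(Y_t,r)}$. It is defined on a disc of uniform radius about $X_{t+1}$. Put
$$h_t(u,e)=f_t^{-1}\big(g_{w_{t+1}}(u)-e\big).$$
The first two derivatives of the $g_w$ are uniformly bounded on $V$. By Lemma 4 and Taylor's formula, there are $\rho>0$ and $\nu<1$, independent of the itinerary, with the following property. The discs $D_t=D(Y_t,\rho/\sigma_t)$ lie in $D(Y_t,r)$, and
$$\sigma_t|h_t(u,e)-Y_t|\le\nu\,\sigma_{t+1}|u-Y_{t+1}|+C|e|\tag{9}$$
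for $u\in D_{t+1}$ and all $|e|$ below a fixed constant.

Tile diameters decay exponentially, so $C_0^{|w_t|+2}\le C\delta(X_t)^{-a}$ for some $a>0$. Choose $\vartheta$, and then $\eta>0$, such that
$$\max(\nu,\theta)<\vartheta<1,\qquad e^{a\eta}\theta\le\vartheta\le e^{-\eta}.$$
By Lemma 3, there are $c>0$ and a compact set $S\subset K_0$ of positive area on which $m_t\to\infty$ and $\delta(X_t)\ge ce^{-\eta m_t}$. The set $S$ does not depend on $\varepsilon$.

For $z\in S$, let $e_t,e_t'$ be the errors in (8) for $T^\tau_{m_t,w_t}$. For small $\varepsilon$, the estimate (8) applies at every $t$, and
$$|e_t|+|e'_t|\le C\varepsilon\vartheta^{m_t},\qquad\delta(X_t)\ge c\,\vartheta^{m_t}.\tag{10}$$

The bidiscs $g_{w_t}(D_t)\times V$ and the maps $T^\tau_{m_t,w_t}$ are our sequence of crossed mappings. We construct its stable disc directly, in order to follow the dependence on $\tau$; compare [HO, Corollary 3.12].

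A sequence $(x_t,y_t)=(g_{w_t}(u_t),y_t)$ in these bidiscs is an orbit exactly when
$$u_t=h_t\big(u_{t+1},e_t(u_t,y_t,\tau)\big),\qquad y_{t+1}=u_t+e'_t(u_t,y_t,\tau).\tag{11}$$
Fix $y_0=y\in V$. For small $\varepsilon$, (9) and (10) show that the first right-hand side lies in the concentric subdisc of $D_t$ of ratio $(1+\nu)/2$. The second lies in a fixed closed hyperbolic disc of $V$.

Each right-hand side is holomorphic on a product of the discs $D_t,D_{t+1},V$. By the Schwarz–Pick lemma, (11) is therefore a fixed point equation for a contraction in the supremum of the hyperbolic distances of the coordinates. The contraction ratio $\kappa<1$ is uniform.

So there is a unique solution. It is holomorphic in $(y,\tau)$, being a uniform limit of iterates. Write
$$\gamma_z(y,\tau)=x_0.$$
For $\tau=0$ the solution has $u_t=Y_t$, so $\gamma_z(y,0)=z$.

Iterating (9), and using $m_{t+i}\ge m_t-i$, gives
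$$|u_t-Y_t|+|x_t-X_t|\le C\varepsilon\sum_{i\ge0}\nu^i\vartheta^{m_t-i}\le C'\varepsilon\vartheta^{m_t}.\tag{12}$$
By (10), for small $\varepsilon$, **the point $x_t$ lies in the same tile as $X_t$ for every $t$**.

### Step 4. The discs are disjoint

Suppose $\gamma_z(y,\tau)=\gamma_{z'}(y,\tau)$ with $z,z'\in S$. The point $x_t$ determines its tile, hence the next map and the next level. By induction, the two solutions have the same $w_t,m_t,x_t,y_t$, and hence the same $u_t$.

By (12), $Y'_t\in D_t$ for all $t$, if $\varepsilon$ is small. Thus $Y'_t=h_t(Y'_{t+1},0)$. Iterating (9) gives $\sigma_0|Y'_0-Y_0|\le\nu^t\rho$ for every $t$. Hence $z=z'$.

### Step 5. At $\tau=1$ the discs lie in $\mathcal B$

Let $Z=(\gamma_z(y,1),y)$. By Step 2, the points $\Phi_{m_t}(x_t,y_t)$ lie on the $F_0$-orbit of $Z$ at strictly increasing times. By (7), the iterates from the $t$-th of these points up to, but excluding, the next lie in pieces of level at least $m_t$. Since $m_t\to\infty$, the $H$-orbit of $Z$ converges to $\mathcal A$.

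It remains to show that $Z\in J^+$. Since $m_t\to\infty$, (5) gives arbitrarily large $T$ with $X_T\in K$.

Repelling periodic points are dense in $K$. Fix a sufficiently dense finite set of them. For each large such $T$, statement (S) gives a graph $x=\psi(y)$ over $V$ in the stable manifold of a saddle of $F_{m_T}$, so close to $X_T$ that
$$f_{T-1}^{-1}\big(\psi(y_T)-e_{T-1}(u_{T-1},y_{T-1},1)\big)\tag{13}$$
always lies in the concentric subdisc of $D_{T-1}$ of ratio $1/2$.

Keep only the unknowns $u_0,\dots,u_{T-1},y_1,\dots,y_T$ in (11), and use (13) as the right-hand side for $u_{T-1}$. The same contraction argument solves this finite system. Its initial point $Z_T$ has an orbit that lands on the graph of $\psi$ at level $m_T$. So $Z_T$ lies on the stable manifold of a saddle of $H$, and $Z_T\in J^+$.

Let $\Delta_k$ be the largest hyperbolic distance between corresponding coordinates, of index at most $k$, of the finite and infinite solutions. Then $\Delta_k\le\kappa\Delta_{k+1}$ for $k\le T-2$, and $\Delta_{T-1}$ is uniformly bounded. Hence $Z_T\to Z$, and $Z\in J^+$.

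### Step 6. Volume

Choose a density point $z_0\in S$ and a repelling fixed point $\zeta$ of $f$. The preimages of $z_0$ are dense in $K$, so some backward orbit of $z_0$ converges to $\zeta$. This orbit avoids $0$, because $z_0\notin\Lambda$.

A forward image of the local unstable manifold of $F_\infty$ at $\iota(\zeta)$ therefore contains the graph of a branch of $f^{-1}$ near $z_0$. Fix a small disc $D$ centred at $z_0$. For small $\varepsilon$, the unstable manifold of a saddle fixed point $\mathsf q$ of $F_0$ contains a graph over a neighbourhood of $\overline D$, with values in $U$. By (12), we may also assume that $|\gamma_z-z|$ is less than a quarter of the radius of $D$.

Let $\psi:D\to V$ be any holomorphic function, and let $z\in S\cap\frac12D$. The map $x\mapsto\gamma_z(\psi(x),\tau)$ sends $D$ into $\frac34D$. So it has a unique fixed point $x_z(\tau)$, which is holomorphic in $\tau$. We have $x_z(0)=z$, and Step 4 shows that $z\mapsto x_z(\tau)$ is injective.

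This is a holomorphic motion of a set of positive area. By (Q6) and Step 5, **the graph of $\psi$ meets $\mathcal B$ in a set of positive area**.

Finally, let $O$ be an open set meeting $J^+$. By (Q4), $O$ contains a small affine bidisc foliated by parallel discs that cross $W^s(\mathsf q)$ transversally. By the inclination lemma, each of these discs has a forward image containing the graph of some $\psi:D\to V$. The Borel set $\mathcal B$ is invariant under $H^{\pm1}$, so each disc meets it in positive area. By Fubini's theorem, $\mathcal B\cap O$ has positive volume. ∎

## 6. Homoclinic tangencies

**Proposition 9.** Let $(H_s)$ be a holomorphic one-parameter family of dissipative Hénon maps with a generic tangency at $s=0$. Then $H_s$ is of type $f$ for arbitrarily small values of $s$.

*Proof.* We carry out the rescaling of [PT] using crossed mappings, so that no linearization is needed. Passing to an iterate, assume that the saddle is fixed. Let its multipliers be $u_s$ and $v_s$, with $|u_s|>1$ and $|u_sv_s|<1$. Put $\rho_n=|u_0|^{-n}$, and fix $\omega$ with $|v_0|<\omega<|u_0|^{-1}$. Thus $\omega^n=o(\rho_n)$.

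*Passage near the saddle.* Straighten the local invariant manifolds, holomorphically in $s$, and rescale. Near $\overline{\mathbb D}^2$ the map becomes
$$(x,y)\mapsto\big(x(u_s+\epsilon_1),\ y(v_s+\epsilon_2)\big),$$
where $\epsilon_1,\epsilon_2$ are $C^1$-small and vanish at the origin.

This is a crossed mapping of degree one of $\mathbb D^2$, and so are its iterates [HO, Proposition 3.7]. Hence each $(x,y)\in\mathbb D^2$ determines a unique orbit segment $(x_j,y_j)_{0\le j\le n}$ in $\mathbb D^2$ with $x_n=x$ and $y_0=y$. Write
$$x_0=A_n(x,y,s),\qquad y_n=B_n(x,y,s).$$
These functions are holomorphic, and $|y_j|\le\omega^j$. In particular $|B_n|\le\omega^n$.

The function $A_n(\cdot,y,s)$ is univalent and vanishes at $0$. Its derivative there is $\prod_{j<n}(u_s+O(\omega^j))^{-1}$, whose modulus is comparable to $\rho_n$ for $|s|\le1/n$. Koebe's theorem gives, on compact subsets of $\mathbb D^2$,
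$$|A_n|\le C\rho_n,\qquad C^{-1}\rho_n\le|\partial_xA_n|\le C\rho_n\qquad(|s|\le1/n).\tag{14}$$

*Passage through the tangency.* A fixed iterate has the form
$$H_s^k(x^*+t,y)=\big(\alpha(t,y,s),\ y^*+\beta(t,y,s)\big).$$
Choose $x^*,y^*\in\mathbb D$, depending holomorphically on $s$, so that $\partial_t\alpha(0,0,s)=\beta(0,0,s)=0$. Because the tangency is generic, we may reparametrize so that
$$\alpha(t,0,s)=s+at^2+O(|t|^3+|s||t|^2),\qquad\beta(t,0,s)=a't+O(|t|^2+|s||t|),$$
with $a\ne0$. Invertibility of $H_s$ gives $a'\ne0$.

*Rescaling.* Let $A_n^*(s)$ and $B_n^*(s)$ be the values of $A_n$ and $B_n$ at $(x^*,y^*,s)$. Evaluating derivatives at this point for $s=0$, put
$$r_n=\frac{\partial_xA_n}{a},\qquad\kappa_n=a'\,\frac{\partial_yA_n}{\partial_xA_n}.$$
By (14), $|r_n|$ is comparable to $\rho_n$ and $\kappa_n$ is bounded. Pass to a subsequence along which $\kappa_n\to\kappa_\infty$.

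For bounded $c$, define $s=s_n(c)$ by
$$\alpha(0,B_n^*(s),s)-A_n^*(s)=ar_n^2c.$$
The left side is $s+O(\rho_n)$ on $|s|\le1/n$. Rouché's theorem gives a unique solution, holomorphic in $c$, with $s=O(\rho_n)$.

Set $(x,y)=(x^*+r_nX,\ y^*+a'r_nY)$ and $\Psi_n(X,Y)=(x,B_n(x,y,s))$. This chart is injective, since the end of an orbit segment determines its beginning. The relation $H_s^{n+k}\Psi_n(X,Y)=\Psi_n(X',Y')$ holds provided that
$$a'r_nY'=\beta(r_nX,B_n,s),\qquad A_n(x',y',s)=\alpha(r_nX,B_n,s),$$
where $B_n=B_n(x,y,s)$.

The first equation gives $Y'=X+o(1)$. For the second, we use two consequences of the Cauchy estimates. We have $B_n-B_n^*=O(\omega^n\rho_n)$. Also, the first derivatives of $A_n$ at $(x^*,y^*,s)$ differ from their values for $s=0$ by $O(n\rho_n^2)$. Hence, uniformly on bounded sets,
$$A_n(x',y',s)=A_n^*+ar_n^2(X'+\kappa_nY')+o(\rho_n^2),$$
$$\alpha(r_nX,B_n,s)=\alpha(0,B_n^*,s)+ar_n^2X^2+o(\rho_n^2).$$
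By Rouché's theorem there is a holomorphic solution
$$(X',Y')=(X^2-\kappa_\infty X+c,\ X)+o(1).$$

Translations of $X$, $Y$ and $c$ turn the limit into $(X^2+c,X)$. The coordinate change $(X,Y)\mapsto(Y'(X,Y),Y)$ tends to the identity. It puts the return map exactly in the form $F_{\phi_{n,c}}$, with $\phi_{n,c}\to x^2+c$. Lemma 7 completes the proof. ∎

**Proof of Theorem B.** Combine (Q5), Proposition 9 and Theorem 8. ∎

**Proof of Theorem A(1).** By Proposition 9 and Theorem 8, it suffices to find a generic tangency as $s$ varies, for one large $M$. Put $q(x)=x^d-x^2$. Orbits correspond to sequences satisfying
$$q(x_t)=M^{-1}(x_{t+1}+bx_{t-1}-s).\tag{15}$$
The zero of $q$ at $1$ is simple, and the zero at $0$ is double.

Fix $|s|<3$ and $x_0=v$ with $|v|<1$. Impose (15) only for $t\neq0$, using the branch of $q^{-1}$ sending $0$ to $1$. For large $M$, this is a fixed point equation for a contraction of ratio $O(1/M)$ on sequences $(x_t)_{t\ne0}$ near $1$. The solution is holomorphic in $(v,s)$, and $x_t=1+O(1/M)$ for $t\ne0$.

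The same contraction estimate shows that, as $t\to\pm\infty$, $x_t$ converges to the constant solution of (15) near $1$. The corresponding fixed point is a saddle, since its trace is large and its determinant is $b$.

Thus $(v,x_{-1}(v,s))$ lies on the unstable manifold of this saddle, and $(x_1(v,s),v)$ lies on its stable manifold. The image of the first curve and the second curve are both graphs over the coordinate $y=v$. Their horizontal separation is
$$\Delta(v,s)=Mq(v)+s-bx_{-1}-x_1=Mq(v)+s-1-b+O(1/M).$$
The error is holomorphic, so its derivatives are also $O(1/M)$ on compact sets.

Hence $\Delta(\cdot,s)$ has a nondegenerate critical point $v(s)=O(M^{-2})$. The critical value is $s-1-b+O(1/M)$, which has a simple zero near $s=1+b$. This is a generic tangency. ∎

**Proof of Theorem A(2).** Put $c=(1+b)\xi-\xi^2$, with $\xi\in\mathbb C$. The fixed point $(\xi,\xi)$ has trace $2\xi$ and determinant $b$. It is a sink for $\xi=0$ and a saddle for large $\xi$. So the bifurcation locus is nonempty, and Theorem B applies. ∎

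**Proof of Corollary C.** Fix $0<|b|<1/9$, and consider
$$(x,y)\mapsto(x^3+sx^2-by,\ x),\qquad s=(1+b-\xi^2)/\xi,\quad\xi\in\mathbb C^*.$$
The origin is always a sink. The fixed point $(\xi,\xi)$ has trace $\xi^2+2(1+b)$. It is a sink when this trace vanishes and a saddle for large $\xi$. By Theorem B, some map in the family is wild. By (Q4), the boundary of the basin of the origin is $J^+$. ∎
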